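\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\def\e{\varepsilon}
\def\O{{\mathcal O}}
\def\FF{{\mathbb F}}
\def\KK{{\mathbb K}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\ol{\overline}
\def\perf{{\mathrm{perf}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}

\title[Subadditivity over non-uniruled bases]{Positivity of canonical divisors and subadditivity of Kodaira dimension over non-uniruled bases}
\author{Claude}
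\date{Autonomous unpublished manuscript}

\begin{document}
\tolerance=9999

\begin{abstract}
Let $f:X\to Y$ be a fibration of smooth projective varieties in positive characteristic whose base is not uniruled. We prove that if the canonical divisor of the generic fiber is pseudo-effective, then so is $K_X-\e f^*K_Y$ for some $\e>0$, however singular the geometric generic fiber is. When $Y$ is moreover of general type, we deduce a numerical form of Iitaka's conjecture, and the conjecture itself if the generic fiber is of general type or has a good minimal model.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a fibration $f:X\to Y$ of smooth projective varieties, with generic fiber $X_\eta$. Iitaka's conjecture predicts that
$$\kappa(X)\ge\kappa(Y)+\kappa(X_\eta).$$
In characteristic zero, Kawamata \cite{Kaw81} and Viehweg \cite{Vie83} derived it from the positivity of $K_{X/Y}$ when $Y$ is of general type. A proof of the general case has recently appeared in \cite{Ope26}.

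In positive characteristic $X_\eta$ is regular, but the geometric generic fiber $X_{\ol\eta}$ can be badly singular. In that case $K_{X/Y}$ need not be pseudo-effective, as Raynaud's surfaces show \cite{Ray78}. The positivity theorems for $K_{X/Y}$ therefore restrict $X_{\ol\eta}$. They ask that it have mild singularities and a nef canonical divisor \cite{Pat14,Eji22}, that it have enough Frobenius stable pluricanonical forms \cite{Pat18,Eji17}, or that it not be uniruled \cite{Pat20}. Cascini, Ejiri, Koll\'ar and Zhang \cite{CEKZ21} showed that Iitaka's inequality itself fails in every positive characteristic. The bases of their examples are uniruled, and they expect the inequality to hold whenever the base is not uniruled \cite[\S1.2]{CEKZ21}.

This paper proves a positivity theorem in that setting, in all dimensions, with no restriction on the singularities of $X_{\ol\eta}$. The ground field is algebraically closed of arbitrary characteristic $p>0$.

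\begin{thm}[Theorem \ref{thm:main}]\label{thm:main intro}
Let $f:X\to Y$ be a surjective morphism of smooth projective varieties. Assume that
\begin{itemize}
\item[(i)] $Y$ is not uniruled, and
\item[(ii)] $K_{X_\eta}$ is pseudo-effective.
\end{itemize}
Then $K_X$ is pseudo-effective. If $f$ is separable, then $K_X-\e f^*K_Y$ is pseudo-effective for some $\e>0$.
\end{thm}

Raynaud's surfaces satisfy (i) and (ii), so one cannot always take $\e=1$. Over a base of general type, any $\e>0$ suffices for subadditivity. Below, $\nu$ is the numerical Kodaira dimension defined by the growth of volumes (Definition \ref{defn:nu}).

\begin{thm}[Theorem \ref{thm:numerical} and Corollary \ref{cor:classical}]\label{thm:iitaka intro}
Let $f:X\to Y$ be a fibration of smooth projective varieties such that $Y$ is of general type and not uniruled.
\begin{itemize}
\item[(1)] We have $\nu(X)\ge\dim Y+\nu(X_\eta)$.
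\item[(2)] If $K_{X_\eta}$ is big, or $X_\eta$ has a good minimal model, or $\dim X_\eta\le2$, then
$$\kappa(X)\ge\kappa(Y)+\kappa(X_\eta).$$
\end{itemize}
\end{thm}

For threefolds with $p>5$ and $K_{X_\eta}$ big, (2) is due to Zhang \cite{Zha19}. Our proof uses neither the minimal model program nor resolution of singularities on $X$. It does not settle the whole expectation of \cite{CEKZ21}. The inequality for $\kappa$ requires $K_{X_\eta}$ to be abundant (Theorem \ref{thm:classical}), and for bases not of general type we obtain only Corollary \ref{cor:any base}.

Since $X_\eta$ is regular, the trace of the absolute Frobenius morphism is surjective on it. This trace is only Frobenius-linear over $Y$, so to use it one has to control the positivity lost under Frobenius direct images. We show that over a non-uniruled variety the loss tends to zero. Here $L_{\min}$ is the minimal strong slope, as in \cite{Lan04}.

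\begin{thm}[Theorem \ref{thm:field} with $X=Y$]\label{thm:frob intro}
Let $Y$ be a smooth projective variety which is not uniruled, and fix a movable curve class on $Y$. Then there are numbers $\e_e\to0$ such that
$$L_{\min}(F^e_*\mathcal E)\ge p^{-e}L_{\min}(\mathcal E)-\e_e$$
for every nonzero torsion-free coherent sheaf $\mathcal E$ on $Y$.
\end{thm}

Slopes on $Y$ do not detect pseudo-effectivity on $X$, so we need this estimate on a suitable field between $k(Y)$ and $k(X)$. In Section \ref{section:frob} we show that if the estimate fails, then some purely inseparable model has canonical divisor of negative degree. In Section \ref{section:rigid} we choose the intermediate field and exclude such models by bend and break. In Section \ref{section:main} we iterate absolute and relative trace maps.

Several steps adapt known ideas. Section \ref{section:frob} uses the argument behind the Jacobson--Bourbaki correspondence \cite{Swe75}, an algebraicity estimate in the style of Bost and Bogomolov--McQuillan \cite{Bos01,BM16} (see also \cite{CP19}), and inseparable quotients as in the proof of Miyaoka's theorem \cite{SB92}. The iteration in Section \ref{section:main} is modeled on those of Siu and P\u aun \cite{Siu98,Pau07}, and the invariant $\lambda$ used there is a variant of the invariant $t$ of \cite[\S4]{Eji17}.

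\subsection{Notation}
Varieties are defined over an algebraically closed field $k$ of characteristic $p>0$. As in \cite{Eji17}, a \emph{fibration} is a separable projective surjective morphism $f$ with $f_*\O_X=\O_Y$.
\begin{itemize}
\item $Y$ is \emph{uniruled} if there is a dominant, possibly inseparable, rational map $\mathbb P^1\times T\dashrightarrow Y$ with $\dim T=\dim Y-1$.
\item $K_{X_\eta}:=K_X|_{X_\eta}$, and $\kappa(X_\eta)$ is its Iitaka dimension.
\item The letters $q,q',q_0,\dots$ denote powers of $p$, and $q=p^e$. We write $F$ for the absolute Frobenius and $L^\perf$ for the perfect closure of a field $L$.
\item A \emph{movable class} on a projective variety $W$ is a linear form on $N^1(W)_{\mathbb R}$ which is nonnegative on effective divisors. By duality, a divisor is pseudo-effective if every movable class is nonnegative on it.
\end{itemize}

\section{Preliminaries}\label{section:prelim}

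\subsection{Bundles over function fields}
We need slopes on many models of many function fields at once. We therefore work with valuations, following \cite{CM20}.

\begin{notation}\label{notation:gamma}
Let $X$ be a smooth projective variety and $\gamma$ a movable class on $X$. Put $\KK:=k(X)^\perf$. A \emph{subfield} is a field between $k$ and $\KK$. The valuation $v_\Gamma$ of a prime divisor $\Gamma\subset X$ extends uniquely to $\KK$. Its valuation ring in a subfield $L$ is denoted by $\O_{L,\Gamma}$. This notation is in force until the end of Section \ref{section:main}.
\end{notation}

\begin{defn}
A \emph{bundle} over a subfield $L$ is a finite-dimensional $L$-vector space $E$ together with \emph{lattices}, that is, finitely generated $\O_{L,\Gamma}$-submodules $E_\Gamma$ spanning $E$. We require that $E_\Gamma$ depend only on the ring $\O_{L,\Gamma}$, and that a basis of $E$ generate $E_\Gamma$ for all but finitely many $\Gamma$. If $0\ne s\in\det E$ is $a_\Gamma$ times a generator of $\det E_\Gamma$, we set
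$$\deg E:=\sum_\Gamma(\gamma\cdot\Gamma)\,v_\Gamma(a_\Gamma).$$
A \emph{weighted bundle} is a bundle with a decreasing, exhaustive, separated and left continuous filtration $(\Fil^sE)_{s\in\mathbb R}$. Its degree is the above sum plus the sum of the jumps, counted with multiplicity. We regard a bundle as a weighted bundle whose only jump is $0$. A \emph{morphism} is a linear map preserving lattices and filtrations. The \emph{slope} is $\mu(E):=\deg E/\dim E$.
\end{defn}

Subspaces, quotients, duals, tensor products and scalar extensions inherit these structures, and the degree is additive in exact sequences. The automorphism $a\mapsto a^{1/q}$ of $\KK$ transports a bundle $E$ over $L$ to a bundle $E^{1/q}$ over $L^{1/q}$, of degree $q^{-1}\deg E$.

Let $\FF$ be a perfect subfield containing $L$. The \emph{slopes over $\FF$}, denoted by $\mu_{\max}(E)$ and $\mu_{\min}(E)$, are the supremum of the slopes of nonzero subspaces and the infimum of the slopes of nonzero quotients of $\FF\otimes_LE$. The usual formal properties hold. We have $\mu_{\min}(E)=-\mu_{\max}(E^*)$. An injective morphism $E\to E'$ gives $\mu_{\max}(E)\le\mu_{\max}(E')$, a surjective one gives $\mu_{\min}(E)\le\mu_{\min}(E')$, and a nonzero one gives $\mu_{\min}(E)\le\mu_{\max}(E')$.

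\begin{thm}[{\cite[Chapter 4]{CM20}, \cite[Appendix C.1]{CM22}}]\label{thm:tensor}
Nonzero weighted bundles over a perfect subfield have Harder--Narasimhan filtrations, and
$$\mu_{\max}(E\otimes E')=\mu_{\max}(E)+\mu_{\max}(E').$$
\end{thm}

The cited results concern ultrametric adelic vector bundles on a proper adelic curve which has a perfect underlying field and no archimedean places. Our places are the $v_\Gamma$, with masses $\gamma\cdot\Gamma$, and one trivial absolute value of mass one, whose norms are the filtrations.

By duality $\mu_{\min}$ is also additive. We use both facts without further mention. If $E$ is semistable, then so is $\Sym^aE$, being a quotient of $E^{\otimes a}$ of the same slope. Hence $\mu_{\max}(\Sym^aE)\le a\mu_{\max}(E)$ for every $E$.

\subsection{Models and curves}
Let $L$ be a finitely generated subfield. A normal projective model $W$ of $L$ is \emph{adapted} if each $\O_{L,\Gamma}$ is the local ring of a point of $W$ of codimension at most one. Adapted models exist. Indeed $L\subseteq k(X)^{1/q}$ for some $q$, and it suffices to flatten the graph of the rational map from $X^{1/q}$ to a model of $L$ \cite{RG71}. A normal projective model dominating an adapted one is adapted.

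A torsion-free sheaf on an adapted model defines a bundle over $L$. Conversely, every bundle comes from such a sheaf, hence from a vector bundle on a higher model. Differential forms on the smooth locus define bundles $\Omega_L$ and $\omega_L=\det\Omega_L$.

If $L/L'$ is finite and purely inseparable, then a bundle over $L$ is also a bundle over $L'$, by push-forward. In particular, for a bundle $E$ over $L$, we write $F^e_*E$ for $E^{1/q}$ regarded as a bundle over $L$.

\begin{lem}\label{lem:duality}
Let $L/L'$ be a purely inseparable extension of finitely generated subfields. The trivial bundle $L$, regarded as a bundle over $L'$, has slope $\frac12(\deg\omega_{L'}-\deg\omega_L)$.
\end{lem}
\begin{proof}
Call this slope $\mu$. The norm of $a\in L$ is $a^{[L:L']}$, so a rank one bundle $N$ over $L$ has slope $\mu+\deg N$ over $L'$. By duality for finite morphisms, the $L'$-dual of $L$ is $\omega_L\otimes\omega_{L'}^{-1}$. Hence $-\mu=\mu+\deg\omega_L-\deg\omega_{L'}$.
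\end{proof}

A \emph{generic curve} on a projective variety $W$ is a dominant morphism of $k$-schemes $u:C\to W$, where $C$ is a smooth projective curve over an algebraically closed extension of $k$. Its class is $D\mapsto\deg u^*D$. We need the following strong form of the duality theorem of \cite{BDPP13}, in which no convex combinations are taken.

\begin{thm}[cf.\ \cite{BYH22}]\label{thm:bdpp}
Let $W$ be a projective variety of dimension $n\ge1$. Every movable class on $W$ is a limit of positive multiples of classes of generic curves.
\end{thm}
\begin{proof}
We may assume that the class $\beta$ is positive on every nonzero pseudo-effective class. On the compact slice $\beta=1$ of the pseudo-effective cone, the volume attains its maximum at a big class $B$. By \cite[Theorem 5.6]{Cut15}, the volume is differentiable at $B$ with differential $n\langle B^{n-1}\rangle$. So $\beta$ is a positive multiple of $\langle B^{n-1}\rangle$. The latter is a limit of classes $\pi_*(A^{n-1})$, where $\pi$ is birational and $A$ is an ample $\mathbb Q$-divisor. Now take normalizations of geometric generic complete intersections of multiples of $A$.
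\end{proof}

\section{Slopes of Frobenius direct images}\label{section:frob}

In this section $K$ is a finitely generated subfield of transcendence degree $n\ge1$, and all slopes are taken over $\FF:=K^\perf$. We prove the following theorem.

\begin{thm}\label{thm:frob}
Assume that $\deg\omega_L\ge0$ for every finitely generated subfield $L$ with $L^\perf=\FF$. Then there are numbers $\e_e\to0$ such that
$$\mu_{\min}(F^e_*E)\ge p^{-e}\mu_{\min}(E)-\e_e$$
for every nonzero bundle $E$ over $K$.
\end{thm}

Let $\m_q$ be the kernel of the multiplication $\FF\otimes_KK^{1/q}\to\FF$. It is generated by the elements $1\otimes b-b\otimes1$. We have $\m_q^{nq}=0$, and $\m_{q'}\subseteq\m_q^{q/q'}$ for $q'\le q$. Given $\theta>0$ and a weighted bundle $E$ over $K^{1/q}$, we define a weighted bundle over $\FF$ by
$$J(E):=\FF\otimes_KE,\qquad \Fil^sJ(E):=\sum_{j\ge0}\m_q^j\cdot(\FF\otimes_K\Fil^{s-j\theta/q}E),$$
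with lattices generated by $1\otimes E_\Gamma$. The purpose of $\theta$ is to produce the term $-j\delta$ in \eqref{eq:concave} below.

\begin{lem}\label{lem:crude}
There is a constant $h$, depending only on $K$, with the following property. For $q_0\le q$ and every nonzero weighted bundle $E$ over $K^{1/q}$, the quotient $M:=\FF\otimes_{K^{1/q_0}}E$ of $J(E)$ satisfies $\mu_{\min}(M)\ge\mu_{\min}(E)-h/q_0$.
\end{lem}
\begin{proof}
We may assume $q>1$. As a bundle, $\m_q/\m_q^2$ is the scalar extension of $\Omega_{K^{1/q}}$, so its minimal slope is $\mu_{\min}(\Omega_K)/q$. Multiplication gives surjective morphisms
$$(\m_q/\m_q^2)^{\otimes j}\otimes(\FF\otimes_{K^{1/q}}E)\to\m_q^jM/\m_q^{j+1}M,$$
and $\m_q^jM=0$ for $j\ge nq/q_0$. So we can take $h=n\max\{0,-\mu_{\min}(\Omega_K)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Suppose that the conclusion fails. Put
$$\rho_q:=\sup_E\bigl(\mu_{\min}(E)-\mu_{\min}(J(E))\bigr),\qquad\rho:=\limsup_{q\to\infty}\rho_q,$$
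where $E$ runs over the nonzero weighted bundles over $K^{1/q}$. Then $\rho\le h$ by Lemma \ref{lem:crude}. For a bundle $E$ over $K$, the weighted bundle $J(E^{1/q})$ is $\FF\otimes_KF^e_*E$ with a filtration whose jumps lie in $[0,n\theta]$. Hence we can fix $\theta>0$ so small that $\rho>0$.

An \emph{operator of level $q$} is a morphism $P:J(E)\to Q$, where $E$ and $Q$ are nonzero weighted bundles over $K^{1/q}$ and $\FF$ respectively. We also view $P$ as a $K$-linear map $E\to Q$. Set
$$g(P):=\mu_{\min}(E)-\mu_{\max}(Q).$$
If $g(P)>\rho_q$, then $P=0$. We call $P$ \emph{$\e$-extremal} if $q\ge1/\e$ and $g(P)\ge\rho-\e$. Nonzero $\e$-extremal operators exist for every $\e>0$.

\step{1} We compose extremal operators. Let $P':J(E')\to Q'$ be $(\e/3)$-extremal of level $q'$. For $q\gg0$ we have $\rho_q\le\rho+\e/3$, and $P'$ is the scalar extension of a morphism $J':=K^{1/q}\otimes_KE'\to Q'_0$ of weighted bundles over $K^{1/q}$. Let $P:J(E)\to Q$ be $(\e/3)$-extremal of such a level $q$, and put $N:=\Hom_{K^{1/q}}(Q'_0,E)$.

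Both $J(N)\otimes_\FF J(E')$ and $J(N\otimes_{K^{1/q}}J')$ have underlying space $\FF\otimes_KN\otimes_KE'$, with the same lattices. The identity is a morphism from the first to the second. Indeed, for $b\in K^{1/q'}$ we have
$$1\otimes1\otimes b-b\otimes1\otimes1=(1\otimes1\otimes b-1\otimes b\otimes1)+(1\otimes b\otimes1-b\otimes1\otimes1),$$
and each summand raises the second filtration by $\theta/q'$. Composing with $J(N\otimes J')\to J(N\otimes Q'_0)\to J(E)\to Q$, we get an operator of level $q'$,
$$P'':J(E')\to\Hom_\FF(J(N),Q),\qquad P''(s')(\psi)=P(\psi(P'(s')))$$
for $s'\in E'$ and $\psi\in N$. Since $\mu_{\min}(J(N))\ge\mu_{\min}(E)-\mu_{\max}(Q')-\rho_q$, we have
$$g(P'')\ge g(P)+g(P')-\rho_q\ge\rho-\e.$$
Thus $P''$ is $\e$-extremal.

\step{2} We construct a field $\Lambda$ between $K$ and $\FF$. Let $I$ be the set of $\sum a_i\otimes b_i\in\FF\otimes_K\FF$ for which there is an $\e>0$ such that
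\begin{equation}\label{eq:relation}
\sum a_iP(b_is)=0\quad\text{for all $\e$-extremal $P:J(E)\to Q$ and all $s\in E$.}
\end{equation}
This makes sense once $\e$ is small. The set $I$ is a proper ideal. Put
$$\Lambda:=\{b\in\FF\mid1\otimes b-b\otimes1\in I\}.$$
This is a ring between $K$ and $\FF$, hence a field. If $K^{1/q_0}\subseteq\Lambda$, then for small $\e$ all $\e$-extremal operators factor through $\FF\otimes_{K^{1/q_0}}E$, so $\rho\le h/q_0$ by Lemma \ref{lem:crude}. Therefore $\Lambda\ne\FF$.

We claim that $I$ equals $I':=\ker(\FF\otimes_K\FF\to\FF\otimes_\Lambda\FF)$. Clearly $I'\subseteq I$. Suppose that $z=\sum_{i=1}^ra_i\otimes b_i$ lies in $I\setminus I'$, with $r$ minimal. We may assume $b_1=1$. Since $I$ is proper, $r\ge2$. By minimality, the $a_i$ are linearly independent over $\Lambda$ and $b_2\notin\Lambda$. Fix $\e$ as in \eqref{eq:relation}.

As $b_2\notin\Lambda$, there are an $(\e/3)$-extremal $P':J(E')\to Q'$, an element $s'\in E'$ and a linear form $\ell$ on $Q'$ such that $\phi(b):=\ell(P'(bs'))$ satisfies $\phi(b_2)\ne b_2\phi(1)$. Let $P$ be any operator as in Step 1 whose level $q$ is so large that $\ell$ is defined over $K^{1/q}$. Apply \eqref{eq:relation} to $P''$ and $s'$, and evaluate at $\psi=\ell(\,\cdot\,)s$. We get $\sum a_iP(\phi(b_i)s)=0$ for all $s\in E$. Hence $\sum a_i\otimes\phi(b_i)\in I$. Subtracting $z\cdot(1\otimes\phi(1))$ gives
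$$\sum_{i=2}^ra_i\otimes(\phi(b_i)-b_i\phi(1))\in I.$$
By minimality this element lies in $I'$. The independence of the $a_i$ now gives $\phi(b_2)=b_2\phi(1)$, a contradiction. So $I=I'$.

\step{3} We bound slopes over $\Lambda$ from above. Put $I_q:=I\cap(\FF\otimes_KK^{1/q})$. For a rank one bundle $N$ over $K^{1/q}$, Step 2 gives
$$\ol J(N):=J(N)/I_qJ(N)=\FF\otimes_\Lambda(\Lambda K^{1/q}\otimes_{K^{1/q}}N).$$
We first show that
\begin{equation}\label{eq:upper}
\mu_{\max}(\ol J(N))\le\deg N.
\end{equation}
Otherwise there is a nonzero $G\subseteq\ol J(N)$ with $\mu_{\min}(G)>\deg N$. Since $I_q$ is finite-dimensional, for small $\e$ every $\e$-extremal $P:J(E)\to Q$ vanishes on $I_qJ(E)$. The morphism $J(N)\otimes J(N^*\otimes E)\to J(E)\to Q$ then induces an operator $P_1:J(N^*\otimes E)\to G^*\otimes Q$ with
$$g(P_1)=g(P)+\mu_{\min}(G)-\deg N.$$
For small $\e$ this forces $P_1=0$. By the definition of $I$, the preimage of $G$ in $J(N)$ then lies in $I_qJ(N)$. So $G=0$, which proves \eqref{eq:upper}.

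The field $\Lambda$ is imperfect and algebraic over $K$, so it has a $p$-basis $y=(y_1,\dots,y_d)$ with $1\le d\le n$. Let $L$ be a finitely generated subfield with $K(y)\subseteq L\subseteq\Lambda$, and let $N$ now be a rank one bundle over $L$. Put
$$J_q(N):=\FF\otimes_{\Lambda^q}(\Lambda\otimes_LN).$$
This is a quotient of the bundle $\FF\otimes_{L^q}N$, hence an unweighted bundle of rank $q^d$. Let $\n$ be the ideal generated by the elements $1\otimes y_i-y_i\otimes1$. We claim that there is a $\delta>0$, depending only on $L$, such that
\begin{equation}\label{eq:concave}
\mu_{\max}(\n^jJ_q(N))\le\deg N-j\delta\quad\text{for all $q$ and all $j\ge0$,}
\end{equation}
where $\mu_{\max}(0)=-\infty$. Choose $q_0$ with $L\subseteq K^{1/q_0}$, and let $N'$ be the scalar extension of $N^{1/q}$ to $K^{1/(qq_0)}$. There is an injective morphism
$$J_q(N)^{1/q}=\FF\otimes_\Lambda(\Lambda^{1/q}\otimes N^{1/q})\to\ol J(N').$$
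Since $1\otimes y_i^{1/q}-y_i^{1/q}\otimes1\in\m_{qq_0}$, it sends $(\n^jJ_q(N))^{1/q}$ into $\Fil^{j\theta/(qq_0)}$. So \eqref{eq:upper} gives \eqref{eq:concave} with $\delta=\theta/q_0$.

The natural map $J_{pq}(N)\to J_q(N)$ is a quotient map of bundles, and its kernel lies in $\n^qJ_{pq}(N)$. Thus
\begin{equation}\label{eq:kernel}
\mu_{\max}\bigl(\ker(J_{pq}(N)\to J_q(N))\bigr)\le\deg N-q\delta.
\end{equation}

\step{4} Consider the perfect field $\Lambda_\infty:=\bigcap_q\Lambda^q$. We show that $\Lambda$ is separable algebraic over $\Lambda_\infty(y)$. Take $L=K(y)$. Let $V_m$ be the $k$-space of polynomials of degree at most $m$ in a transcendence basis of $K/k$. Let $N_m$ be the bundle with underlying space $L$ whose lattices are generated by $V_m$. Then $\deg N_m=mh_0$, where $h_0:=\deg N_1\ge0$.

Let $M_q\subseteq J_q(N_m)$ be the span of $1\otimes V_m$. Its rank is $r_q:=\dim_{\Lambda^q}(\Lambda^qV_m)\le q^d$. It has a basis contained in every lattice, so $\deg M_q\ge0$. Applying \eqref{eq:concave} and \eqref{eq:kernel} to the image and the kernel of $M_{pq}\twoheadrightarrow M_q$, we get
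$$0\le r_qmh_0+(r_{pq}-r_q)(mh_0-q\delta),\quad\text{so}\quad r_q\ge\Bigl(1-\frac{mh_0}{q\delta}\Bigr)r_{pq}.$$
Let $q_1\ge1$ be the least power of $p$ with $q_1\delta\ge4mh_0$. The numbers $mh_0/(q\delta)$ with $q\ge q_1$ have sum at most $1/2$. Hence $r_q\le2q_1^d$ for all $q$.

The nondecreasing sequence $r_q$ therefore stabilizes, and one subset of $V_m$ is a basis of $\Lambda^qV_m$ for all $q\gg0$. The coordinates of any element of $V_m$ in this basis lie in $\Lambda_\infty$. It follows that
$$\dim_{\Lambda_\infty}(\Lambda_\infty V_m)\le2q_1^d=O(m^d).$$
So $\Lambda$ has transcendence degree at most $d$ over $\Lambda_\infty$. The $y_i$ are $p$-independent in $\Lambda$. Hence they are algebraically independent over the perfect field $\Lambda_\infty$, and $\Lambda/\Lambda_\infty(y)$ is separable by Mac Lane's criterion. This proves the assertion.

\step{5} We derive a contradiction. By Step 4 there is a finitely generated subfield $L_0\subseteq\Lambda_\infty$ such that $L:=KL_0(y)$ is separable algebraic over $L_0(y)$. Put $L_q:=L^qL_0\subseteq\Lambda^q$. The monomials $y^\alpha$ with $0\le\alpha_i<q$ span $L$ over $L_q$, and they form a basis of $\Lambda$ over $\Lambda^q$. Hence $J_q(L)=\FF\otimes_{L_q}L$ as bundles, where $L$ denotes the trivial bundle.

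By \eqref{eq:concave} and \eqref{eq:kernel} for this field $L$, we have $\deg J_{pq}(L)\le-(p^d-1)q^d\cdot q\delta$. So $\mu(J_{pq}(L))\le-q\delta/2$, and Lemma \ref{lem:duality} gives
$$\deg\omega_{L_{pq}}\le\deg\omega_L-q\delta.$$
This is negative for $q\gg0$. Since $L_{pq}^\perf=\FF$, it contradicts the hypothesis.
\end{proof}

\section{Non-uniruled bases and an intermediate field}\label{section:rigid}

Slopes can change when the perfect field is enlarged. In this section we enlarge $k(Y)$ just enough to prevent this, and we check that the resulting field satisfies the hypothesis of Theorem \ref{thm:frob}.

\begin{lem}\label{lem:curve}
Let $W$ be an adapted model of a finitely generated subfield $L$. Let $T$ be a vector bundle of rank $r\ge2$ on $W$ with $\mu_{\max}(T)<0$ over $L^\perf$. Then there is a generic curve $u:C\to W$ such that $u^*T$ is a subsheaf of a direct sum of line bundles of negative degree.
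\end{lem}
\begin{proof}
Let $\pi:\mathbb P\to W$ be the fiber product of $r$ copies of $\mathbb P(T)$, with tautological quotients $\pi^*T\to\O(\xi_j)$. Define a homomorphism $\beta:\mathrm{Pic}(\mathbb P)\to\mathbb R$ by
$$\beta\Bigl(\pi^*D+\sum a_j\xi_j\Bigr):=\deg\O_W(D)+\mu_{\max}(T)\sum a_j.$$
If this divisor class is effective, then all $a_j\ge0$ and $\O_W(D)\otimes\bigotimes_j\Sym^{a_j}T$ has a nonzero section. The maximal slope of this bundle is then nonnegative, and hence so is the value of $\beta$. A numerically trivial divisor plus any ample $\mathbb Q$-divisor is ample, so $\beta$ vanishes on numerically trivial divisors. Thus $\beta$ is a movable class.

By Theorem \ref{thm:bdpp} there is a generic curve on $\mathbb P$ on which every $\xi_j$ has negative degree. Since $\pi^*T\to\bigoplus\O(\xi_j)$ is generically an isomorphism, its composite with $\pi$ is as required.
\end{proof}

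\begin{thm}\label{thm:field}
Let $f:X\to Y$ be a surjective morphism onto a projective variety of positive dimension which is not uniruled. Then there is a field $K$ with $k(Y)\subseteq K\subseteq k(X)$ such that:
\begin{itemize}
\item[(1)] for every nonzero bundle over $K$, the slopes $\mu_{\max}$ and $\mu_{\min}$ over $K^\perf$ equal those over $\KK$;
\item[(2)] there are $\e_e\to0$ with $\mu_{\min}(F^e_*E)\ge p^{-e}\mu_{\min}(E)-\e_e$ for every nonzero bundle $E$ over $K$.
\end{itemize}
\end{thm}
\begin{proof}
\step{1} We construct $K$. Put $\FF_0:=k(Y)^\perf$. Suppose that $\FF_i$ has been defined, and that there is a bundle $E_i$ over $\FF_i$ whose maximal destabilizing subspace $N_i\subseteq\KK\otimes E_i$ is not defined over $\FF_i$. Then let $\FF_{i+1}$ be the perfect closure of the field generated over $\FF_i$ by the ratios of the Pl\"ucker coordinates of $N_i$.

A perfect subfield is determined by its intersection with $k(X)$, and every subfield of $k(X)$ is finitely generated. So the process stops, say at $\FF=\FF_s$. The field $K:=\FF\cap k(X)$ satisfies $K^\perf=\FF$ and (1).

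By Theorem \ref{thm:frob}, it remains to exclude a finitely generated $L$ with $L^\perf=\FF$ and $\deg\omega_L<0$. Suppose that such an $L$ exists.

\step{2} We find a suitable curve on a model of $L$. Replacing $L$ by $L^{1/q}$, we may assume that $k(Y)\subseteq L$, that $E_i$ is defined over $L_i:=L\cap\FF_i$, and that $N_i$ is defined over $L$, for all $i<s$. Choose adapted models $W_i$ of $L_i$ on which $E_i$ is a vector bundle. Choose an adapted model $W$ of $L$ which maps to $Y$ and to all $W_i$, and on which each $N_i$ is a subbundle of the pullback of $E_i$. Put $T_i:=\mathcal Hom(N_i,E_i/N_i)$. Then $\mu_{\max}(T_i)<0$.

On a suitable normal projective birational model $\pi:W'\to W$ there is an exact sequence
$$0\to\mathcal A\to\mathcal B\to\pi^*\Omega_W\to0$$
with $\mathcal A$ and $\mathcal B$ locally free. Indeed, write $\Omega_W$ as a quotient of a vector bundle, and make the pullback of the kernel locally free modulo torsion. The sequence stays exact on every generic curve. Put $\mathcal D:=\det\mathcal B\otimes(\det\mathcal A)^{-1}$. Since $W$ is adapted, $\mathcal D$ defines the bundle $\omega_L$, so it has negative degree.

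Apply Lemma \ref{lem:curve} to $\mathcal D^{\oplus2}\oplus\bigoplus_i\pi^*T_i$. We obtain a generic curve $u:C\to W$, defined over an algebraically closed field $k'$, such that
$$\deg u^*\Omega_W<0\quad\text{and}\quad H^0(C,u^*T_i)=0\text{ for all }i.$$
Here the degree includes the length of the torsion. Both properties persist when $u$ is composed with the $k'$-linear Frobenius. This multiplies the degree by $p$ and does not change the genus $g$. So we may assume that $-\deg u^*\Omega_W>g\dim W$. Enlarging $k'$, we may also choose $c\in C(k')$ mapping to the generic point of $W$.

\step{3} We deform $u$. Its image meets the smooth locus of $W_{k'}$, so \cite[Theorem I.2.16]{Kol96} gives
\begin{align*}
\dim_{[u]}\Hom(C,W_{k'})&\ge\dim\Hom(u^*\Omega_W,\O_C)-\dim\Ext^1(u^*\Omega_W,\O_C)\\
&=-\deg u^*\Omega_W+(1-g)\dim W>\dim W.
\end{align*}
Hence $u$ belongs to a nonconstant family $U:C\times S\to W_{k'}$ over a smooth connected curve $S$, with $U$ constant on $\{c\}\times S$. The morphisms $U$ and $u\circ\mathrm{pr}_1$ induce two embeddings of $\FF$ into $k'(C\times S)^\perf$. Let $\FF'$ be the perfect subfield on which they agree. Since the family is nonconstant, $\FF'\ne\FF$.

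The induced family of maps $C\to Y_{k'}$ is constant. Otherwise bend and break \cite[Corollary 1.7]{KM98} would give a rational curve through a geometric generic point of $Y$, and $Y$ would be uniruled. So $\FF_0\subseteq\FF'$.

Suppose that $\FF_i\subseteq\FF'$. Then the induced family of maps to $W_i$ is constant, so $U^*N_i$ is a family of subbundles of the fixed vector bundle $u^*E_i$. The tangent space of the Quot scheme at $u^*N_i$ is $H^0(C,u^*T_i)=0$. Hence this family is constant, which means that $\FF_{i+1}\subseteq\FF'$. By induction $\FF'=\FF$, a contradiction.
\end{proof}

\section{Main theorem}\label{section:main}

\begin{thm}\label{thm:main}
Let $f:X\to Y$ be a surjective morphism of smooth projective varieties. Assume that $Y$ is not uniruled and that $K_{X_\eta}$ is pseudo-effective. Then $K_X$ is pseudo-effective. If $f$ is separable, then $K_X-\e f^*K_Y$ is pseudo-effective for some $\e>0$.
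\end{thm}

We may assume $\dim Y\ge1$. Fix a movable class $\gamma$ on $X$, and let $K$ be the field given by Theorem \ref{thm:field}. A divisor $D$ on $X$ defines a rank one bundle $\O(D)$ over $k(X)$, of degree $\gamma\cdot D$. It contains the $k(Y)$-vector space
$$H_\eta(D):=H^0(X_\eta,\O_X(D)|_{X_\eta}).$$
A subspace of $H_\eta(D)$ always means a nonzero $k(Y)$-subspace. For subspaces $V\subseteq H_\eta(D)$ and $V'\subseteq H_\eta(D')$, we write $VV'\subseteq H_\eta(D+D')$ for the span of the products.

\begin{defn}
A \emph{presentation} of $V\subseteq H_\eta(D)$ is a bundle $E$ over $K$ together with a $K$-linear map $E\to\O(D)$ which preserves lattices and whose image contains $V$. Let $\lambda_0(V)$ be the supremum of $\mu_{\min}(E)$ over all presentations, and put
$$\lambda(V):=\lim_{j\to\infty}\lambda_0(V^j)/j.$$
\end{defn}

\begin{lem}\label{lem:lambda}
The limit exists, and both $\lambda_0$ and $\lambda$ have the following properties.
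\begin{itemize}
\item[(1)] $-\infty<\lambda(V)\le\gamma\cdot D$. If $V$ lies in the span of $H^0(X,D)$, then $\lambda(V)\ge0$.
\item[(2)] $\lambda(VV')\ge\lambda(V)+\lambda(V')$. If $V'\subseteq V$, then $\lambda(V')\ge\lambda(V)$.
\item[(3)] Regarding $V$ as a subspace of $H_\eta(D+f^*M)$, for a divisor $M$ on $Y$, adds $\gamma\cdot f^*M$ to $\lambda(V)$.
\end{itemize}
\end{lem}
\begin{proof}
By Fekete's lemma it suffices to treat $\lambda_0$. The tensor product of two presentations is a presentation, which gives (2). Since $k(Y)\subseteq K$, we can twist presentations by $\O_Y(M)$, which gives (3). Global sections give presentations by trivial bundles. With (3), this proves the lower bounds in (1). Finally, a presentation gives a nonzero morphism $\KK\otimes E\to\KK\otimes\O(D)$, so $\mu_{\min}(E)\le\gamma\cdot D$ by Theorem \ref{thm:field} (1).
\end{proof}

Let $T$ be either $Y$ or $\operatorname{Spec}k$, and let $\varphi:X\to T$ be the structure morphism. The trace of the relative Frobenius morphism of $\varphi$ (see \cite[\S2.3]{Eji17}) gives $\O_X$-linear maps
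$$\Phi^e_{X/T}:F^e_*\O_X(K_{X/T}+qD)\to\O_X(K_{X/T}+D)\otimes\varphi^*F^e_*\O_T.$$
For $T=\operatorname{Spec}k$ this is the absolute trace, which we denote by $\Phi^e_X$.

\begin{lem}\label{lem:trace}
Let $V\subseteq H_\eta(K_{X/T}+D)$. Suppose that for infinitely many $q$ we are given $U_q\subseteq H_\eta(K_{X/T}+qD)$ with $V\otimes1\subseteq\Phi^e_{X/T}(U_q)$. Then
$$\lambda(V)\ge\liminf_q\lambda_0(U_q)/q.$$
\end{lem}
\begin{proof}
Put $D':=K_{X/T}+D$. Fix $q$ and a presentation $E$ of $U_q$. The trace gives a $K$-linear map $F^e_*E\to\O(D')\otimes\varphi^*F^e_*\O_T$ which preserves lattices and whose image contains $V\otimes1$. Choose a divisor $M$ on $T$ and a homomorphism $\tau:F^e_*\O_T\to\O_T(M)$ with $\tau(1)\ne0$. Multiplying in the algebra $F^e_*\O_T$ and then applying $\tau$, we get a presentation
$$(F^e_*E)^{\otimes j}\to\O(jD'+\varphi^*M)$$
of $V^j$. Hence $\lambda_0(V^j)\ge j\mu_{\min}(F^e_*E)-\gamma\cdot\varphi^*M$ for all $j$. By Theorem \ref{thm:field} (2),
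$$\lambda(V)\ge\mu_{\min}(F^e_*E)\ge\mu_{\min}(E)/q-\e_e.$$
Take the supremum over $E$ and let $q\to\infty$.
\end{proof}

We say that a statement holds for \emph{sufficiently ample} $G$ if there is a divisor $G_0$ on $X$ such that it holds whenever $G-G_0$ is nef. We write $s_B$ for the canonical section of an effective divisor $B$. The next lemma does not involve $\gamma$. Its proof is a standard argument (cf.\ \cite{Pat14} and \cite[\S3]{Eji17}).

\begin{lem}\label{lem:surj}
\begin{itemize}
\item[(1)] $H_\eta(G)H_\eta(G')=H_\eta(G+G')$ for sufficiently ample $G$ and $G'$.
\item[(2)] Let $B\ge0$ be a divisor on $X$. Let $q_0>1$ exceed the multiplicity of $B$ at every point, and put $c:=1/(q_0-1)$. For sufficiently ample $G$ and every power $q$ of $q_0$,
$$\Phi^e_X\bigl(s_B^{c(q-1)}H_\eta(K_X+qG-c(q-1)B)\bigr)=H_\eta(K_X+G).$$
\item[(3)] If $f$ is separable, there is a divisor $B\ge0$ on $X$ such that, for sufficiently ample $G$ and every $q$,
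$$\Phi^e_{X/Y}\bigl(H_\eta(K_{X/Y}+qG)\bigr)\supseteq s_BH_\eta(K_{X/Y}+G-B)\otimes1.$$
\end{itemize}
\end{lem}
\begin{proof}
(1) Apply Fujita's vanishing theorem to the ideal of the diagonal of $X_\eta\times_\eta X_\eta$.

(2) By the choice of $q_0=p^{e_0}$, the trace $F^{e_0}_*\omega_X(-B)\to\omega_X$ is surjective. By Fujita's vanishing theorem for its kernel, the map $H_\eta(K_X+q_0G-B)\to H_\eta(K_X+G)$ is surjective for sufficiently ample $G$. If $G-cB$ is nef, this applies to each divisor $G+(q_0^i-1)(G-cB)$ in place of $G$. Composing these maps gives (2).

(3) The scheme $X_{\ol\eta}$ is reduced and Gorenstein. The images of the traces $F^e_*\omega_{X_{\ol\eta}}\to\omega_{X_{\ol\eta}}$ stabilize to a subsheaf $\sigma$ \cite[Lemma 13.1]{Gab04}, and $F_*\sigma\to\sigma$ is surjective. On the smooth locus $\sigma$ equals $\omega_{X_{\ol\eta}}$, so $\sigma\supseteq\omega_{X_{\ol\eta}}(-B_{\ol\eta})$ for some $B\ge0$ on $X$. As in (2), the trace $H^0(\sigma(qG_{\ol\eta}))\to H^0(\sigma(G_{\ol\eta}))$ is surjective for sufficiently ample $G$ and all $q$.

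The left side of (3) is a vector space over $k(Y)^{1/q}$. Its scalar extension to $k(\ol\eta)$ is the image of $H^0(\omega_{X_{\ol\eta}}(qG_{\ol\eta}))$ under the trace, so it contains $H^0(\sigma(G_{\ol\eta}))$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In Steps 1 and 2, $S\subseteq H_\eta(D)$ is an arbitrary subspace, and $G$ is sufficiently ample independently of $D$ and $S$.

\step{1} We show that
\begin{equation}\label{eq:absolute}
\lambda(SH_\eta(G+K_X))\ge\lambda(SH_\eta(G)).
\end{equation}
By Lemma \ref{lem:surj} (1) we have
\begin{equation}\label{eq:Uq}
U_q:=(SH_\eta(G))^{q-1}\cdot SH_\eta(G+K_X)=S^qH_\eta(K_X+qG).
\end{equation}
Since $\Phi^e_X(s^q\xi)=s\Phi^e_X(\xi)$, Lemma \ref{lem:surj} (2) with $B=0$ shows that $\Phi^e_X(U_q)\supseteq SH_\eta(G+K_X)$. Also $\liminf\lambda_0(U_q)/q\ge\lambda(SH_\eta(G))$ by Lemma \ref{lem:lambda}. So \eqref{eq:absolute} follows from Lemma \ref{lem:trace}.

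\step{2} Suppose that $f$ is separable. Let $B$ be as in Lemma \ref{lem:surj} (3), and let $q_0$ and $c\in(0,1]$ be as in Lemma \ref{lem:surj} (2). We show that
\begin{equation}\label{eq:gain}
\lambda(SH_\eta(G+2K_X))\ge\lambda(SH_\eta(G))+c\,\gamma\cdot f^*K_Y.
\end{equation}
Consider the following subspaces of $H_\eta(D+G+K_X)$:
$$V_1:=S\,s_BH_\eta(G+K_X-B),\qquad V_2:=SH_\eta(G+K_X).$$
Repeat Step 1 with $K_{X/Y}$, $\Phi^e_{X/Y}$ and Lemma \ref{lem:surj} (3), and then apply Lemma \ref{lem:lambda} (3). Together with \eqref{eq:absolute}, this gives
$$\lambda(V_1)\ge\lambda(SH_\eta(G))+\gamma\cdot f^*K_Y,\qquad\lambda(V_2)\ge\lambda(SH_\eta(G)).$$
One more absolute trace removes the factor $s_B$. For a power $q$ of $q_0$, put
\begin{align*}
U'_q&:=V_1^{c(q-1)}\,V_2^{(1-c)(q-1)}\cdot SH_\eta(G+2K_X)\\
&\phantom{:}=S^q\,s_B^{c(q-1)}H_\eta\bigl(K_X+q(G+K_X)-c(q-1)B\bigr).
\end{align*}
Then $\Phi^e_X(U'_q)\supseteq SH_\eta(G+2K_X)$ by Lemma \ref{lem:surj} (2). Lemma \ref{lem:trace} gives $\lambda(SH_\eta(G+2K_X))\ge c\lambda(V_1)+(1-c)\lambda(V_2)$, which proves \eqref{eq:gain}. For arbitrary $f$, Step 1 gives \eqref{eq:gain} with $c=0$.

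\step{3} We iterate. Fix an ample divisor $A$ on $X$ and an integer $l\ge1$. Since $lK_X+A$ is big on $X_\eta$, there are an even integer $a>0$ and a nonzero $s\in H_\eta(a(lK_X+A))$. Taking $a$ large, we may assume that $H_\eta(aA)$ is spanned by $H^0(X,aA)$. Choose $G$ so that $G+iK_X$ is sufficiently ample for $0\le i\le al$.

Apply \eqref{eq:gain} $al/2$ times and then multiply by $H_\eta(aA)$. The resulting subspace $SH_\eta(G+a(lK_X+A))$ contains $S\,sH_\eta(G)$. So for every $S$,
$$\lambda(S\,sH_\eta(G))\ge\lambda(SH_\eta(G))+\tfrac12alc\,\gamma\cdot f^*K_Y.$$
By induction on $j$ and Lemma \ref{lem:lambda} (1),
$$\gamma\cdot\bigl(ja(lK_X+A)+G\bigr)\ge\lambda(s^jH_\eta(G))\ge\lambda(H_\eta(G))+\tfrac12jalc\,\gamma\cdot f^*K_Y.$$
Letting first $j$ and then $l$ tend to infinity, we get $\gamma\cdot(K_X-\frac c2f^*K_Y)\ge0$. The number $c$ does not depend on the movable class $\gamma$, so the theorem follows.
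\end{proof}

\section{Iitaka's conjecture}\label{section:iitaka}

We now apply Theorem \ref{thm:main} in the following situation.

\begin{notation}\label{notation:fib}
Let $f:X\to Y$ be a fibration of smooth projective varieties such that $Y$ is not uniruled. Put $m:=\dim Y$, and fix an effective very ample divisor $H$ on $Y$ and an ample divisor $A$ on $X$.
\end{notation}

\begin{defn}\label{defn:nu}
Let $Z$ be a regular projective variety over a field, with an ample divisor $A_Z$. If $K_Z$ is pseudo-effective, put
$$\nu(Z):=\liminf_{l\to\infty}\frac{\log\vol(lK_Z+A_Z)}{\log l}.$$
Otherwise put $\nu(Z):=-\infty$.
\end{defn}

This does not depend on $A_Z$, and $\nu(Z)\ge\kappa(Z)$. If $K_Z$ is nef, then $\nu(Z)$ is its usual numerical dimension.

\begin{thm}\label{thm:numerical}
In the setting of Notation \ref{notation:fib}, suppose that $Y$ is of general type. Then $\nu(X)\ge\dim Y+\nu(X_\eta)$.
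\end{thm}
\begin{proof}
We may assume that $K_{X_\eta}$ is pseudo-effective. For $V\subseteq H_\eta(D)$, let $t(V)$ be the least integer $t\ge0$ such that $V$ lies in the $k(Y)$-span of $H^0(X,D+tf^*H)$. Then $t(VV')\le t(V)+t(V')$. So the space $U_q$ of \eqref{eq:Uq} satisfies $t(U_q)\le q(t(SH_\eta(G))+1)$ for $q\gg0$.

The space $H^0(Y,H)$ contains a $p$-basis of $k(Y)$, so $H^0(Y,qmH)$ spans $k(Y)$ over $k(Y)^q$. Applying $\Phi^e_X$, we obtain
$$t(SH_\eta(G+K_X))\le t(SH_\eta(G))+m+1$$
for every $S$ and sufficiently ample $G$. Take $l$, $a$ and $G$ as in Step 3 of the proof of Theorem \ref{thm:main}, and put $V:=H_\eta(a(lK_X+A))$ and $t_0:=t(H_\eta(G))$. The same iteration gives $t(V^jH_\eta(G))\le jal(m+1)+t_0$. Therefore, with $D_l:=lK_X+A+l(m+2)f^*H$,
$$h^0(X,jaD_l+G+t_0f^*H)\ge\dim_{k(Y)}V^j\cdot h^0(Y,jalH).$$
Let $d:=\dim X_\eta$. By Fujita's approximation theorem \cite[Theorem 3.3]{LM09}, the number $\lim_jd!\dim V^j/(ja)^d$ tends to $\vol((lK_X+A)|_{X_\eta})$ as $a\to\infty$. Hence
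$$\vol(D_l)\ge l^m\vol((lK_X+A)|_{X_\eta}).$$
Since $K_Y$ is big, Theorem \ref{thm:main} gives an integer $b>0$ such that $bK_X-f^*H$ is pseudo-effective. Thus $\vol(l(1+b(m+2))K_X+A)\ge\vol(D_l)$. As $\vol(lK_X+A)$ is nondecreasing in $l$, the theorem follows.
\end{proof}

Next we turn to the Kodaira dimension itself.

\begin{thm}\label{thm:classical}
In the setting of Notation \ref{notation:fib}, suppose that $Y$ is of general type and that $\kappa:=\kappa(X_\eta)\ge0$. Suppose also that $K_{X_\eta}$ is abundant, in the sense that $\dim H_\eta(jK_X+G)=O(j^\kappa)$ for every divisor $G$ on $X$. Then
$$\kappa(X)\ge\kappa(Y)+\kappa(X_\eta).$$
\end{thm}
\begin{proof}
By Theorem \ref{thm:main} we can choose $b>0$ such that $bK_X-f^*H$ is pseudo-effective and $|bK_{X_\eta}|$ has an image of dimension $\kappa$. Take $a\gg0$ and $M\in|bK_X+af^*H|$. We regard sections as rational functions. Then $H^0(X,M)$ spans $H_\eta(M)$ and generates a field of transcendence degree $m+\kappa$ containing $k(Y)$. Let $L$ be the algebraic closure of this field in $k(X)$.

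The divisor $P:=M-(a+1)f^*H$ is pseudo-effective. So there is a divisor $G$ with $H^0(X,jP+G)\ne0$ for all $j\ge1$ \cite[Proposition 4.6]{Eji17}. Our aim is to replace $G$ by a multiple of $M$.

\step{1} We show that the $L$-span $\mathcal U$ of $\bigcup_jH_\eta(jM+G)$ is finite-dimensional. Suppose that $u_1,\dots,u_r\in H_\eta(j_0M+G)$ are independent over $L$. Then
$$\dim H_\eta((j+j_0)M+G)\ge r\dim H_\eta(M)^j\ge r\binom{j+\kappa}{\kappa}$$
for all $j$. The abundance hypothesis therefore bounds $r$. Let $\ell_1,\dots,\ell_r:\mathcal U\to L$ be the coordinates with respect to a basis.

\step{2} We show that for each prime divisor $\Gamma\subset X$ there is a constant $c_\Gamma$ with $v_\Gamma(\ell_i(u))\ge v_\Gamma(u)-c_\Gamma$ for all $u\in\mathcal U$, provided that $v_\Gamma$ is nontrivial on $L$. The ring $R:=\O_{L,\Gamma}$ is an excellent discrete valuation ring, so the completion $\widehat L$ is separable over $L$. Since $L$ is algebraically closed in $k(X)$, the ring $k(X)\otimes_L\widehat L$ is a domain. Hence $\O_{X,\Gamma}\otimes_R\widehat R$ is a noetherian domain. By Krull's intersection theorem it embeds into its completion with respect to a uniformizer of $R$, which is $\widehat\O_{X,\Gamma}$. So $v_\Gamma$ extends to a norm on $\mathcal U\otimes_L\widehat L$. Linear forms on a finite-dimensional normed space over a complete field are bounded, which proves the assertion.

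\step{3} We complete the proof. Choose a birational morphism $\pi:X'\to X$ from a normal projective variety and a morphism $g:X'\to Z$ to a projective model of $L$. Choose a divisor $G'$ on $X'$ such that $H^0(X',G')$ contains a basis of $\mathcal U$. Over a small dense open set $Z^\circ\subseteq Z$, the $\ell_i$ extend to homomorphisms $g_*\O_{X'}(G')\to\O_Z$, and all components of $\pi^*M$, $\pi^*f^*H$, $\pi^*G$ and $G'$ dominate $Z$.

Let $\Sigma$ be the sum of the finitely many prime divisors of $X$ whose strict transforms are disjoint from $g^{-1}(Z^\circ)$. Their valuations are nontrivial on $L$. The support of $f^*H$ lies in $\Sigma$, so $P$ is effective outside $\Sigma$.

Let $0\ne u\in H^0(X,jP+G)\subseteq\mathcal U$. Then $u$ is a section of $G'$ over $Z^\circ$, so each $\ell_i(u)$ is regular outside $\Sigma$. By Step 2, there is a $c>0$ independent of $j$ such that $\ell_i(u)\in H^0(X,jP+c\Sigma)$. At least one $\ell_i(u)$ is nonzero.

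Along each component of $\Sigma$, some ratio of two nonzero sections of a multiple of $M$ vanishes. So each component is contained in a divisor linearly equivalent to a multiple of $M$. Hence there is an $a'>0$ such that
$$jP+a'M\sim(j+a')bK_X-(j-aa')f^*H$$
has a nonzero section for every $j\ge1$. Taking $j>aa'$, we get $\kappa(X)\ge\kappa(X,M)\ge m+\kappa$.
\end{proof}

\begin{cor}\label{cor:classical}
In the setting of Notation \ref{notation:fib}, suppose that $Y$ is of general type. If $K_{X_\eta}$ is big, or $X_\eta$ has a good minimal model, or $\dim X_\eta\le2$, then $\kappa(X)\ge\kappa(Y)+\kappa(X_\eta)$.
\end{cor}
\begin{proof}
We may assume $\kappa(X_\eta)\ge0$, and we check the hypothesis of Theorem \ref{thm:classical}. It is clear if $K_{X_\eta}$ is big or $\dim X_\eta\le1$. If $X_\eta$ has a good minimal model, it follows by pushing sections forward to that model, whose canonical divisor is semi-ample. Regular projective surfaces of nonnegative Kodaira dimension over any field have good minimal models \cite{Tan18,Tan20}.
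\end{proof}

In relative dimension one, Chen and Zhang \cite{CZ15} proved subadditivity over every base, with $X_\eta$ replaced by the normalization of $X_{\ol\eta}$. That curve can be rational even when $K_{X_\eta}$ is ample. Zhang \cite{Zha19} treated singular geometric generic fibers in all dimensions under nefness and relative semi-ampleness hypotheses. For non-uniruled bases of any Kodaira dimension, Theorem \ref{thm:main} gives the following.

\begin{cor}\label{cor:any base}
In the setting of Notation \ref{notation:fib}, suppose that $K_{X_\eta}$ is pseudo-effective. Then $\nu(X)\ge\nu(Y)$. If $K_X$ is nef, then $\nu(X)\ge\nu(Y)+\nu(X_\eta)$. In particular, Iitaka's inequality holds if $K_X$ is semi-ample.
\end{cor}
\begin{proof}
We may assume that $K_Y$ is pseudo-effective. Choose $b>0$ with $bK_X-f^*K_Y$ pseudo-effective. If $N$ is ample on $X$, then $H_\eta(jN)$ is spanned by global sections for $j\gg0$. Hence
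$$\vol(lbK_X+N+f^*H)\ge\vol(N+f^*(lK_Y+H))\ge\vol(N|_{X_\eta})\vol(lK_Y+H).$$
Take $N=A$ in general, and $N=lK_X+A$ if $K_X$ is nef.
\end{proof}

\end{document}
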